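\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Oc}{\mathbb{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Spin}{Spin}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}

\title[Shadows on special families of subspaces]{Isoperimetric inequalities for shadows\\ on special families of subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all probability measures on the Grassmannian, in any dimension and codimension, for which the ball has the smallest mean shadow among compact sets of given volume. They are exactly the measures whose subspaces cover the unit sphere uniformly. This solves the isoperimetric problem for mean shadows in the integral geometry of every compact group acting transitively on the sphere, including the special Lagrangian, associative, Cayley and octonionic cases. The inequality holds for negative moments of the shadows as well, and it contains a Blaschke--Santal\'o inequality on the octonionic plane. The proof combines a Fourier identity for projected measures with a Hardy inequality along lines.
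\end{abstract}

\maketitle

\section{Introduction}

Many basic measurements of a body are averages of the volumes of its orthogonal projections, or shadows. By Kubota's formula, averaging over all $k$-dimensional subspaces gives the quermassintegrals of a convex body. By the Alexandrov--Fenchel inequality, each of them is smallest for the ball when the volume is fixed. If the ambient space carries more structure, the natural averages run over special subspaces only: complex, Lagrangian, or calibrated in the sense of \cite{HL}. Such averages are basic invariants in the integral geometry of groups acting transitively on the sphere, see \cite{Alesker,Bernig,BernigG2,BF,KW}. In general they are not given as mixed volumes, and the special families are not preserved by the reflections used in Steiner symmetrization. The classical proofs of the isoperimetric inequality therefore do not apply.

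In this work we decide, for an arbitrary family of subspaces, whether the ball minimizes the mean shadow. Let $1\le k\le d-1$, let $G(d,k)$ be the Grassmannian of $k$-dimensional subspaces of $\R^d$, and let $P_F$ be the orthogonal projection onto $F\in G(d,k)$. We write $\sigma$ and $\sigma_F$ for the uniform probability measures on $\sph^{d-1}$ and on $\sph^{d-1}\cap F$. We call a Borel probability measure $\nu$ on $G(d,k)$ a \emph{uniform cover} if
\begin{equation}\label{eq:cover}
\int_{G(d,k)}\int \varphi\,d\sigma_F\,d\nu(F)=\int\varphi\,d\sigma
\qquad\text{for every }\varphi\in C^0(\sph^{d-1}).
\end{equation}
The name is borrowed from the discrete setting of \cite{BT}, where the coordinate axes are covered and the extremal sets are boxes. If a compact group $G\subset O(d)$ is transitive on $\sph^{d-1}$, then every $G$-invariant $\nu$ is a uniform cover.

For a compact subset $D$ of an $n$-dimensional Euclidean space, let $|D|$ be its $n$-dimensional volume and let
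\[
r(D)=\big(|D|/\kappa_n\big)^{1/n}
\]
be its volume radius, where $\kappa_n$ is the volume of the unit ball. Shadows are always measured inside $F$. We say that a nonempty compact set $K$ is \emph{thick} if it is the support of the Lebesgue measure restricted to $K$. Replacing a set by this support preserves its volume and does not increase its shadows. The central result is the following.

\begin{teo}\label{thm:main}
Let $\nu$ be a uniform cover on $G(d,k)$. Set $s=d$ if $d-k$ is even, and $s=d-1$ if $d-k$ is odd. Then every compact set $K\subset\R^d$ with $|K|>0$ satisfies
\begin{equation}\label{eq:main}
\int_{G(d,k)} r(P_FK)^{-s}\,d\nu(F)\le r(K)^{-s}.
\end{equation}
Assume that $K$ is thick. If $d-k$ is odd, equality holds if and only if $K$ is a ball. If $d-k$ is even, equality holds if and only if $K$ is an ellipsoid and $P_FK$ is a ball for $\nu$-a.e.\ $F$.
\end{teo}

Neither convexity of $K$ nor regularity of $\nu$ is required. Condition \eqref{eq:cover} says precisely that the ball is a stationary point of the mean shadow under a volume constraint. Thus stationarity already forces global minimality.

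\begin{cor}\label{cor:mean}
For a Borel probability measure $\nu$ on $G(d,k)$, the inequality
\begin{equation}\label{eq:mean}
\int_{G(d,k)}|P_FK|\,d\nu(F)\ge \kappa_k\,r(K)^k
\end{equation}
holds for every compact $K\subset\R^d$ if and only if $\nu$ is a uniform cover. In this case balls are the only thick sets giving equality.
\end{cor}

In particular, \eqref{eq:mean} holds for the invariant measure on each of the following families: the subspaces of $\C^n$ with prescribed K\"ahler angles, the special Lagrangian subspaces of $\C^n$, the associative or coassociative subspaces of $\R^7$, the Cayley subspaces of $\R^8$, and any orbit of $Sp(n)$ or $\Spin(9)$.

For lines over a division algebra, \eqref{eq:main} is invariant under a noncompact group and becomes an inequality of Blaschke--Santal\'o type. In the octonionic plane $\Oc^2=\R^{16}$ the lines are
\[
L_a=\{(x,ax):x\in\Oc\}\quad(a\in\Oc),\qquad L_\infty=\{(0,y):y\in\Oc\}.
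\]
Below, $h_K$ denotes the support function of $K$.

\begin{cor}\label{cor:oct}
Let $\nu$ be the $\Spin(9)$-invariant probability measure on the lines of $\Oc^2$. Then every compact set $K\subset\Oc^2$ with $|K|>0$ satisfies
\begin{equation}\label{eq:oct}
|K|\int |P_LK|^{-2}\,d\nu(L)\le\frac1{70}.
\end{equation}
A thick set gives equality if and only if it is an ellipsoid such that, after a translation,
\begin{equation}\label{eq:octell}
h_K(x,y)^2=\alpha|x|^2+2\langle bx,y\rangle+\beta|y|^2
\end{equation}
for some $\alpha,\beta>0$ and $b\in\Oc$ with $|b|^2<\alpha\beta$.
\end{cor}

Earlier results concern particular families. For the full Grassmannian and convex bodies, Milman and Yehudayoff \cite{MY} proved Lutwak's conjecture, which is \eqref{eq:main} with the larger exponent $s=kd$. The extension to compact sets was asked for by Gardner \cite[Problem~9.4]{Gardner}. The case $k=1$ is in \cite[Section~8.1]{MY}, and the case $k=d-1$ was obtained recently in \cite{Shadows}. We do not improve on these results. For $k=1$ and $k=d-1$ the rotation invariant measure is in fact the only uniform cover, so the new content of Theorem~\ref{thm:main} lies in the range $2\le k\le d-2$.

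For restricted families, Abardia and Wannerer \cite{AW} proved isoperimetric inequalities for a range of unitarily invariant valuations of degree $2$ and $3$ on convex bodies. Saroglou and Wannerer \cite{SW} formulated the complex and quaternionic analogues of Lutwak's inequality, and verified the case of lines for unit balls of complex and quaternionic norms. We are not aware of earlier sharp inequalities of this kind for general families, or for the groups $G_2$, $\Spin(7)$ and $\Spin(9)$.

To prove Theorem~\ref{thm:main} we place a probability measure on $K$ and compute one energy in two ways. By \eqref{eq:cover}, the energy of the measure is the $\nu$-average of the energies of its projections. This is the identity behind Mattila's estimates of projections by capacities \cite{Mattila}. For $k=1$ it is also the starting point of the Fourier proof of the Blaschke--Santal\'o inequality by Bianchi and Kelly \cite{BK}. We bound the energy from above in terms of $|K|$, and the energy of each projection from below in terms of $|P_FK|$. Nothing is lost for the ball, because the extremal measure of the first bound projects onto the extremal measure of the second.

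The lower bound, Theorem~\ref{thm:lower}, is a Saint-Venant inequality for the polyharmonic operator. It is classical for the Laplacian, and the planar biharmonic case is treated in \cite{ABLL}. We derive it by averaging one-dimensional Hardy inequalities over all directions, a method due to Davies \cite{Davies} and applied to higher order operators by Owen \cite{Owen}. In place of their mean distance we use the geometric mean of the distance to the boundary along rays. For a ball this quantity is given by the power of a point, and no constant is lost.

Section~\ref{sec:prelim} fixes the notation and recalls the known results that we use. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. In Section~\ref{sec:special} we show that the ball is not optimal for any other family, prove the two corollaries, and discuss the exponent.

\section{Preliminary results}\label{sec:prelim}

Throughout, $B_r$ is the closed ball of radius $r$ centered at the origin. The symbol $\sigma$ denotes the uniform probability measure on the unit sphere of the space under consideration.

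\subsection{Uniform covers}
Condition \eqref{eq:cover} is the equality of the two Borel measures $\int\sigma_F\,d\nu(F)$ and $\sigma$. It therefore extends to all non-negative Borel functions $\varphi$. If $\nu$ is invariant under a compact group which is transitive on the sphere, then $\int\sigma_F\,d\nu(F)$ is an invariant probability measure, and so it equals $\sigma$.

For a compact set $K$, the function $F\mapsto|P_FK|$ is upper semicontinuous, hence Borel. It is positive if $|K|>0$.

\subsection{The energy}
For a finite measure $\mu$ with compact support in $\R^n$ we set $\widehat\mu(\xi)=\int e^{-ix\cdot\xi}\,d\mu(x)$. For $s>0$ we define
\begin{equation}\label{eq:energy}
\E_s(\mu)=\int_{\sph^{n-1}}\int_0^\infty|\widehat\mu(t\theta)|^2\,t^{s-1}\,dt\,d\sigma(\theta)
=\frac1{n\kappa_n}\int_{\R^n}|\widehat\mu(\xi)|^2|\xi|^{s-n}\,d\xi .
\end{equation}
This energy is translation invariant. It is multiplied by $r^{-s}$ when $\mu$ is pushed forward by $x\mapsto rx$.

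Let $\mu$ be a measure on $\R^d$ and let $\mu^F$ be its push-forward by $P_F$, regarded as a measure on $F$. The Fourier transform of $\mu^F$ is the restriction of $\widehat\mu$ to $F$. Applying \eqref{eq:cover} to the inner integral in \eqref{eq:energy}, we obtain for every uniform cover $\nu$
\begin{equation}\label{eq:slice}
\E_s(\mu)=\int_{G(d,k)}\E_s(\mu^F)\,d\nu(F).
\end{equation}

\subsection{The model measures}
For $s>0$ with $s>n-2$, let $\mu_{s,n}$ be the probability measure on $B_1\subset\R^n$ with density proportional to $(1-|x|^2)^{(s-n)/2}$. For $s=n-2>0$, let $\mu_{s,n}=\sigma$. We use the formula
\begin{equation}\label{eq:bessel}
\widehat\mu_{s,n}(\xi)=j_s(|\xi|),\qquad j_s(t):=2^{s/2}\,\Gamma\Big(1+\frac s2\Big)\,\frac{J_{s/2}(t)}{t^{s/2}},
\end{equation}
where $J_{s/2}$ is the Bessel function of the first kind, see \cite[Lemma~3.1]{MRST}. The function $j_s$ does not depend on $n$. Hence $\mu_{s,d}$ projects onto $\mu_{s,k}$, and
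\begin{equation}\label{eq:gamma}
\gamma_s:=\E_s(\mu_{s,n})=\int_0^\infty j_s(t)^2\,t^{s-1}\,dt
\end{equation}
does not depend on $n$ either. It is finite because $J_{s/2}(t)=O(t^{-1/2})$ as $t\to\infty$.

\subsection{Rearrangement inequalities}
Let $u^*$ denote the symmetric decreasing rearrangement of a function $u\ge0$. Riesz's inequality \cite[Theorem~3.7]{LL} gives, for $0<\varepsilon<n$ and non-negative $u,v$ vanishing at infinity,
\begin{equation}\label{eq:riesz}
\iint \frac{u(x)v(y)}{|x-y|^{n-\varepsilon}}\,dx\,dy\le\iint\frac{u^*(x)v^*(y)}{|x-y|^{n-\varepsilon}}\,dx\,dy .
\end{equation}

For $d\ge2$, let $\dot H^{1/2}(\R^d)\subset L^{2d/(d-1)}(\R^d)$ be the completion of $C_c^\infty(\R^d)$ for the Hilbert norm
\[
[u]^2=\frac1{(2\pi)^d}\int|\xi|\,|\widehat u(\xi)|^2\,d\xi=c_d\iint\frac{|u(x)-u(y)|^2}{|x-y|^{d+1}}\,dx\,dy .
\]
By \cite[Theorem~A.1]{FS}, every non-negative $u\in\dot H^{1/2}(\R^d)$ satisfies
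\begin{equation}\label{eq:FS}
[u^*]\le[u],
\end{equation}
and equality holds only if $u$ is a translate of $u^*$.

\section{The inequality for uniform covers}\label{sec:proof}

This section contains the proof of Theorem~\ref{thm:main}. The first step is a Hardy inequality on an interval, which follows from standard properties of Legendre functions.

\begin{lemma}\label{lem:hardy}
Let $m\ge1$ be an integer and let $h\in H_0^m(a,b)$ be real-valued. Then
\[
\int_a^b|h^{(m)}(t)|^2\,dt\ge(2m)!\int_a^b\frac{h(t)^2}{\big((t-a)(b-t)\big)^m}\,dt,
\]
with equality if and only if $h$ is a multiple of $\big((t-a)(b-t)\big)^m$.
\end{lemma}

\begin{proof}
By translation and scaling we may assume that $(a,b)=(-1,1)$. Integration by parts shows that $h^{(m)}$ is orthogonal to the polynomials of degree less than $m$. Thus $h^{(m)}=\sum_{n\ge m}a_nP_n$ in $L^2$, where $P_n$ are the Legendre polynomials. For $n\ge m$ set
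\[
h_n(t)=\frac1{2^nn!}\frac{d^{n-m}}{dt^{n-m}}(t^2-1)^n=\frac{(n-m)!}{(n+m)!}\,(t^2-1)^mP_n^{(m)}(t).
\]
Then $h_n\in H^m_0(-1,1)$ and $h_n^{(m)}=P_n$, so that $h=\sum_{n\ge m}a_nh_n$ uniformly. The orthogonality relation for associated Legendre functions reads
\[
\int_{-1}^1(1-t^2)^mP_n^{(m)}P_l^{(m)}\,dt=\delta_{nl}\,\frac{(n+m)!}{(n-m)!}\,\|P_n\|_{L^2}^2 .
\]
Hence the $h_n$ are orthogonal for the weight $(1-t^2)^{-m}$, and
\[
\int_{-1}^1\frac{h^2}{(1-t^2)^m}\,dt=\sum_{n\ge m}\frac{(n-m)!}{(n+m)!}\,a_n^2\,\|P_n\|_{L^2}^2 .
\]
The factor $(n-m)!/(n+m)!$ is strictly decreasing in $n$ and equals $1/(2m)!$ for $n=m$. Since $h_m$ is a multiple of $(1-t^2)^m$, the lemma follows.
\end{proof}

We next introduce the weight which results from averaging over directions. Let $D\subset\R^k$ be compact. For $x\in D$ and $v\in\sph^{k-1}$ we set
\[
\rho(x,v)=\max\{t\ge0:\ [x,x+tv]\subset D\},
\]
and we put $\rho(x,v)=0$ for $x\notin D$. This function is bounded and upper semicontinuous. We define
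\begin{equation}\label{eq:w}
w_v(x)=\rho(x,v)\,\rho(x,-v),\qquad
w_D(x)=\exp\int\log w_v(x)\,d\sigma(v)=\exp\Big(2\int\log\rho(x,v)\,d\sigma(v)\Big),
\end{equation}
with $e^{-\infty}=0$. If $D=B_r$, the intersecting chords theorem gives
\begin{equation}\label{eq:power}
w_v(x)=w_{B_r}(x)=r^2-|x|^2\qquad\text{for }|x|<r\text{ and every }v .
\end{equation}

\begin{lemma}\label{lem:mean}
Let $D\subset\R^k$ be compact with $r=r(D)>0$, and let $m\ge1$. Then
\[
\int_{\R^k}w_D^m\,dx\le\int_{B_r}(r^2-|x|^2)^m\,dx .
\]
\end{lemma}

\begin{proof}
For $0<\varepsilon<1$ consider the potential
\[
U_\varepsilon^D(x)=\frac{\varepsilon}{k\kappa_k}\int_D|x-y|^{\varepsilon-k}\,dy .
\]
By Jensen's inequality and polar coordinates centered at $x\in D$,
\begin{equation}\label{eq:wU}
w_D(x)^{\varepsilon/2}\le\int\rho(x,v)^\varepsilon\,d\sigma(v)\le U_\varepsilon^D(x).
\end{equation}
The second inequality is an equality when $D$ is a ball.

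Let $M=2m/\varepsilon>1$ and $\varphi=(U_\varepsilon^D)^{M-1}\chi_D$. Since $\varphi^*$ vanishes outside $B_r$, inequality \eqref{eq:riesz} and H\"older's inequality give
\[
\int_D(U_\varepsilon^D)^M\,dx=\int\varphi\,U_\varepsilon^D\,dx\le\int\varphi^*\,U_\varepsilon^{B_r}\,dx
\le\Big(\int_D(U_\varepsilon^D)^M\,dx\Big)^{1-\frac1M}\Big(\int_{B_r}(U_\varepsilon^{B_r})^M\,dx\Big)^{\frac1M}.
\]
The function $U_\varepsilon^D$ is bounded, so we may divide. Together with \eqref{eq:wU} this yields
\[
\int w_D^m\,dx\le\int_{B_r}(U_\varepsilon^{B_r})^M\,dx=\int_{B_r}\Big(\int\rho_{B_r}(x,v)^\varepsilon\,d\sigma(v)\Big)^{2m/\varepsilon}dx,
\]
where $\rho_{B_r}$ is the function $\rho$ of the ball. The last integrand is at most $(2r)^{2m}$. For $|x|<r$ it converges to $w_{B_r}(x)^m$ as $\varepsilon\to0^+$. We conclude by dominated convergence and \eqref{eq:power}.
\end{proof}

The two lemmas combine into a sharp lower bound for the energy of a measure in terms of the volume of its support.

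\begin{teo}\label{thm:lower}
Let $m\ge0$ be an integer and let $s=k+2m$. Let $D\subset\R^k$ be compact with $|D|>0$, and let $\mu$ be a probability measure supported in $D$. Then
\begin{equation}\label{eq:lower}
\E_s(\mu)\ge\gamma_s\,r(D)^{-s}.
\end{equation}
If $m\ge1$ and equality holds, then $\mu$ is the push-forward of $\mu_{s,k}$ by a map $x\mapsto c+r(D)\,x$.
\end{teo}

\begin{proof}
We may assume that $\E_s(\mu)<\infty$. Since $\widehat\mu$ is bounded, $\mu$ then has a density $g\in H^m(\R^k)$. By Plancherel's theorem and rotation invariance,
\begin{equation}\label{eq:dir}
\E_s(\mu)=c_{k,m}\int_{\sph^{k-1}}\int_{\R^k}|\partial_v^mg|^2\,dx\,d\sigma(v)
\end{equation}
for a constant $c_{k,m}>0$. If $m=0$, the Cauchy--Schwarz inequality gives $\int g^2\ge1/|D|$, with equality for the uniform measure $\mu_{k,k}$ on $B_1$. This proves \eqref{eq:lower} in that case. From now on $m\ge1$, and we use the convention $0/0=0$.

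Fix $v\in\sph^{k-1}$. On almost every line $\ell$ parallel to $v$, the function $g$ agrees a.e.\ with a function in $H^m(\ell)\subset C^{m-1}(\ell)$ which vanishes on the open set $\ell\setminus D$. This function and its first $m-1$ derivatives vanish on the closure of $\ell\setminus D$. The complement of that closure is a countable union of disjoint bounded open intervals. On each such interval $(a,b)$ the function belongs to $H_0^m(a,b)$, and $w_v=(t-a)(b-t)$ there. Applying Lemma~\ref{lem:hardy} on every interval and integrating over the lines, we obtain
\begin{equation}\label{eq:hardyv}
\int|\partial_v^mg|^2\,dx\ge(2m)!\int\frac{g^2}{w_v^m}\,dx .
\end{equation}
We average over $v$ and use in turn Jensen's inequality, the Cauchy--Schwarz inequality with $\int g=1$, and Lemma~\ref{lem:mean}. With $r=r(D)$ this gives
\begin{equation}\label{eq:chain}
\frac{\E_s(\mu)}{c_{k,m}(2m)!}\ge\int g^2\Big(\int w_v^{-m}\,d\sigma(v)\Big)dx\ge\int\frac{g^2}{w_D^m}\,dx\ge\frac1{\int w_D^m\,dx}\ge\frac1{\int_{B_r}(r^2-|x|^2)^m\,dx}.
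\end{equation}
The last term is a constant multiple of $r^{-s}$. For $D=B_1$ and $\mu=\mu_{s,k}$ the density is a multiple of $(1-|x|^2)^m$. By \eqref{eq:power} and Lemma~\ref{lem:hardy}, every step in \eqref{eq:chain} is then an equality. In view of \eqref{eq:gamma}, this identifies the constant and proves \eqref{eq:lower}.

Assume now that equality holds in \eqref{eq:lower}, and hence throughout \eqref{eq:chain}. Equality in the Cauchy--Schwarz inequality gives $g=\lambda w_D^m$ a.e.\ for some $\lambda>0$. Equality in Jensen's inequality gives $w_v(x)=w_D(x)$ for a.e.\ $(x,v)$ with $g(x)\neq0$. Finally, \eqref{eq:hardyv} is an equality for a.e.\ $v$. For such $v$ and for almost every line parallel to $v$, Lemma~\ref{lem:hardy} shows that $g$ is a multiple of $w_v^m$ on each of the intervals above. By the previous two facts, for a.e.\ $v$ and almost every line, each of these multiples is either $0$ or $\lambda$. Thus, on such a line, $u:=(g/\lambda)^{1/m}$ agrees a.e.\ with
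\begin{equation}\label{eq:bumps}
t\mapsto\max\Big\{0,\ \sup_i\,(t-a_i)(b_i-t)\Big\}
\end{equation}
for a family of disjoint intervals $(a_i,b_i)$.

The sum of \eqref{eq:bumps} and $t^2$ is convex, being a supremum of convex functions. Therefore $\partial_v^2(u+|x|^2)\ge0$ in the sense of distributions for a.e.\ $v$, and so for every $v$. It follows that $u+|x|^2$ agrees a.e.\ with a convex function, and we may take $u$ continuous. On the open set $\{u>0\}$, formula \eqref{eq:bumps} gives $\partial_v^2u=-2$ for a.e.\ $v$, so the Hessian of $u$ equals $-2I$ there. On each component of $\{u>0\}$ we thus have $u=r_i^2-|x-c_i|^2$. Since $u$ vanishes on the boundary of the component, the component is the open ball with center $c_i$ and radius $r_i$.

These balls are disjoint and contained in $D$, so $\sum_ir_i^k\le r^k$. On the other hand $u=w_D$ a.e., and equality in the last step of \eqref{eq:chain} gives $\sum_ir_i^s=r^s$. Since $s>k$, there is only one ball, and its radius is $r$. This is the claimed form of $\mu$.
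\end{proof}

In the ambient space we need the opposite bound for one well chosen measure. For $s=d-1$ this is the isoperimetric inequality for Riesz capacity \cite{Betsakos,MH}. We include a proof in order to have the equality case.

\begin{lemma}\label{lem:upper}
Let $d\ge2$ and $s\in\{d-1,d\}$. Let $K\subset\R^d$ be compact with $|K|>0$. Then there is a probability measure $\mu$ supported in $K$ such that
\begin{equation}\label{eq:upper}
\E_s(\mu)\le\gamma_s\,r(K)^{-s}.
\end{equation}
For $s=d$ one can take the uniform measure on $K$, and \eqref{eq:upper} is an equality. For $s=d-1$ one can make the inequality strict, unless $K$ is a ball up to a null set.
\end{lemma}

\begin{proof}
Set $a_d=(2\pi)^d/(d\kappa_d)$ and $r=r(K)$. If $s=d$ and $\mu$ is uniform on $K$, Plancherel's theorem gives $\E_d(\mu)=a_d/|K|$. The same formula for $B_1$ gives $\gamma_d=a_d/\kappa_d$, and the claim follows.

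Let $s=d-1$ and define
\[
\capa(K)=\min\big\{[u]^2:\ u\in\dot H^{1/2}(\R^d),\ u\ge1\text{ a.e.\ on }K\big\}.
\]
The constraint defines a nonempty closed convex set not containing $0$. So there is a unique minimizer $u$, and $\capa(K)>0$. By truncation $0\le u\le1$, and thus $u=1$ a.e.\ on $K$.

By minimality, the scalar product $(u,\varphi)$ in $\dot H^{1/2}$ is non-negative if $\varphi\ge0$ a.e.\ on $K$, and vanishes if $\varphi=0$ a.e.\ on $K$. Hence $\lambda=(-\Delta)^{1/2}u$ is a non-negative measure supported in $K$. Taking $\varphi\in C_c^\infty(\R^d)$ equal to $1$ near $K$, we find $\lambda(K)=(u,\varphi)=(u,u)=\capa(K)$. Since $\widehat\lambda=|\xi|\,\widehat u$, the probability measure $\mu=\lambda/\capa(K)$ satisfies
\begin{equation}\label{eq:Ecap}
\E_{d-1}(\mu)=\frac{a_d}{\capa(K)}.
\end{equation}
The function $u^*$ equals $1$ a.e.\ on $B_r$. By \eqref{eq:FS} and scaling,
\begin{equation}\label{eq:isocap}
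\capa(K)=[u]^2\ge[u^*]^2\ge\capa(B_r)=r^{d-1}\capa(B_1).
\end{equation}
Let $u_1$ be the minimizer for $B_1$. The measure $\mu_{d-1,d}$ has a density in $L^{2d/(d+1)}$, so Plancherel's theorem and the Cauchy--Schwarz inequality give
\[
1=\Big(\int u_1\,d\mu_{d-1,d}\Big)^2\le[u_1]^2\,\frac{\E_{d-1}(\mu_{d-1,d})}{a_d}=\frac{\capa(B_1)\,\gamma_{d-1}}{a_d}.
\]
Combining this with \eqref{eq:Ecap} and \eqref{eq:isocap}, we obtain \eqref{eq:upper}.

If \eqref{eq:upper} is an equality, then so is \eqref{eq:isocap}, and $u$ is a translate of $u^*$. Up to null sets, $\{u=1\}$ is then a ball $B'$ which contains $K$. Since $u$ is admissible for $B'$, we have $\capa(B')\le\capa(K)=\capa(B_r)$. Hence $|B'|\le|K|$, and $K=B'$ up to a null set.
\end{proof}

The main theorem now follows from \eqref{eq:slice} and the two energy bounds.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the choice of $s$, the number $m=(s-k)/2$ is a non-negative integer. Let $\mu$ be the measure given by Lemma~\ref{lem:upper}. Each $\mu^F$ is supported in $P_FK$. By Theorem~\ref{thm:lower}, \eqref{eq:slice} and \eqref{eq:upper},
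\begin{equation}\label{eq:final}
\gamma_s\int r(P_FK)^{-s}\,d\nu(F)\le\int\E_s(\mu^F)\,d\nu(F)=\E_s(\mu)\le\gamma_s\,r(K)^{-s}.
\end{equation}
This proves \eqref{eq:main}. Balls clearly give equality.

Let $K$ be thick and assume that equality holds. If $d-k$ is odd, Lemma~\ref{lem:upper} shows that $K$ is a ball up to a null set. Being thick, $K$ is a ball.

If $d-k$ is even, then $s=d$, $m\ge1$, and $\mu$ is the uniform measure on $K$. We translate $K$ so that $\mu$ has mean zero, and we write the covariance matrix of $\mu$ as $A/(d+2)$, with $A$ positive definite. For $\nu$-a.e.\ $F$ equality holds in Theorem~\ref{thm:lower}. Since $\mu^F$ has mean zero, \eqref{eq:bessel} gives
\[
\widehat\mu(\xi)=j_d(r_F|\xi|)\qquad\text{for }\xi\in F,\quad\text{where }r_F=r(P_FK).
\]
Comparing second derivatives at the origin, we find that $\langle A\xi,\xi\rangle=r_F^2|\xi|^2$ for $\xi\in F$. Consider the closed set of those $\theta\in\sph^{d-1}$ for which
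\[
\widehat\mu(t\theta)=j_d\big(t\langle A\theta,\theta\rangle^{1/2}\big)\qquad\text{for every }t\ge0 .
\]
It contains $\sph^{d-1}\cap F$ for $\nu$-a.e.\ $F$. By \eqref{eq:cover} it has full measure, so it is the whole sphere. Thus $\mu$ is the uniform measure on the ellipsoid $A^{1/2}B_1$, and $K$ is this ellipsoid. Its support function $\langle A\xi,\xi\rangle^{1/2}$ equals $r_F|\xi|$ on $F$, which means that $P_FK$ is a ball.

Conversely, let $K$ be a centered ellipsoid such that $P_FK$ is a ball for $\nu$-a.e.\ $F$. For such $F$ we have $h_K=r(P_FK)$ on $\sph^{d-1}\cap F$. By \eqref{eq:cover} and the formula for the volume of the polar body $K^\circ$,
\[
\int r(P_FK)^{-d}\,d\nu(F)=\int h_K^{-d}\,d\sigma=\frac{|K^\circ|}{\kappa_d}=\frac{\kappa_d}{|K|}=r(K)^{-d}.
\]
Hence equality holds in \eqref{eq:main}.
\end{proof}

\begin{remark}
The first two steps of \eqref{eq:final} are valid for every probability measure $\mu$ on $K$, whenever $s-k$ is an even non-negative integer. For $0<s<d$ the energy $\E_s(\mu)$ is a constant multiple of $\iint|x-y|^{-s}\,d\mu\,d\mu$, and for $d-2\le s<d$ the measure $\mu_{s,d}$ is the equilibrium measure of $B_1$, see \cite{Landkof}. Therefore, if $s\in\{d-2,d-1\}$ and $s-k$ is even and non-negative, then
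\[
\int r(P_FK)^{-s}\,d\nu(F)\le C_s(K)^{-s}.
\]
Here $C_s(K)$ is the radius of the ball having the same Riesz $s$-capacity as $K$. In particular, in even codimension the ball has the smallest mean shadow also among compact sets of positive volume and given Newtonian capacity.
\end{remark}

\section{Other families and sharpness of the exponent}\label{sec:special}

We first show that condition \eqref{eq:cover} cannot be weakened, not even for convex bodies close to the ball.

\begin{lemma}\label{lem:necessary}
If $\nu$ is not a uniform cover, then \eqref{eq:mean} fails for some smooth convex bodies arbitrarily close to $B_1$.
\end{lemma}

\begin{proof}
Choose $\varphi\in C^\infty(\sph^{d-1})$ such that
\[
\delta:=\iint\varphi\,d\sigma_F\,d\nu(F)-\int\varphi\,d\sigma<0 .
\]
For small $t>0$ the function $1+t\varphi$ is the support function of a smooth convex body $K_t$. Its restriction to $F$ is the support function of $P_FK_t$. The first variation of volume gives, uniformly in $F$,
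\[
r(K_t)=1+t\int\varphi\,d\sigma+O(t^2),\qquad r(P_FK_t)=1+t\int\varphi\,d\sigma_F+O(t^2).
\]
Therefore
\[
\int|P_FK_t|\,d\nu(F)-\kappa_k\,r(K_t)^k=k\kappa_k\,\delta\,t+O(t^2),
\]
which is negative for small $t>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mean}]
Necessity is Lemma~\ref{lem:necessary}. Let $\nu$ be a uniform cover. We may assume that $|K|>0$. By Jensen's inequality and Theorem~\ref{thm:main},
\[
\Big(\int r(P_FK)^k\,d\nu\Big)^{1/k}\ge\Big(\int r(P_FK)^{-s}\,d\nu\Big)^{-1/s}\ge r(K),
\]
which is \eqref{eq:mean}. If $K$ is thick and equality holds, then equality holds in \eqref{eq:main}, and $r(P_FK)=r(K)$ for $\nu$-a.e.\ $F$. Thus $K$ is an ellipsoid, which we may take centered, and $h_K=r(K)$ on $\sph^{d-1}\cap F$ for $\nu$-a.e.\ $F$. By \eqref{eq:cover} the function $h_K$ is constant, so $K$ is a ball.
\end{proof}

We turn to lines over a division algebra $\F\in\{\C,\Hq,\Oc\}$ of real dimension $k\in\{2,4,8\}$. We work in $\F^n$ with $n\ge2$, and with $n=2$ if $\F=\Oc$. The groups $U(n)$, $Sp(n)$ and $\Spin(9)$, respectively, act transitively on the unit sphere and permute the lines, see \cite{GWZ}. So the invariant probability measure $\nu$ on the lines is a uniform cover. Since $d=kn$ and $d-k$ is even, Theorem~\ref{thm:main} gives
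\begin{equation}\label{eq:lines}
|K|\int|P_LK|^{-n}\,d\nu(L)\le\frac{\kappa_{kn}}{\kappa_k^n}.
\end{equation}
For thick sets, equality holds exactly for the translates of those centered ellipsoids $K$ for which the quadratic form $h_K^2$ is a multiple of the squared norm on each line. Here we have passed from almost every line to every line by continuity. For $\F=\C$ or $\Hq$, this condition says that $h_K^2$ is invariant under multiplication by unit scalars.

\begin{proof}[Proof of Corollary~\ref{cor:oct}]
Since $\kappa_{16}=\pi^8/8!$ and $\kappa_8=\pi^4/4!$, the constant in \eqref{eq:lines} is $(4!)^2/8!=1/70$. It remains to find the positive definite quadratic forms $Q$ on $\Oc^2$ which are multiples of the squared norm on each line.

The lines $L_0$ and $L_\infty$ force
\[
Q(x,y)=\alpha|x|^2+2\langle Tx,y\rangle+\beta|y|^2
\]
for some real linear map $T:\Oc\to\Oc$. Since $|ax|=|a||x|$, the condition on $L_a$ says that
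\[
\langle Tx,ax\rangle=\langle(Tx)\bar x,a\rangle
\]
is a multiple of $|x|^2$. This holds for every $a\in\Oc$ if and only if $(Tx)\bar x=b|x|^2$ for all $x$, where $b=T1$. By alternativity $(z\bar x)x=z|x|^2=(zx)\bar x$, so the last condition is equivalent to $Tx=bx$. Finally, the form \eqref{eq:octell} is positive definite exactly when $\alpha,\beta>0$ and $|b|^2<\alpha\beta$.
\end{proof}

\begin{remark}
The left-hand side of \eqref{eq:lines} is invariant under $SL_n(\C)$, $SL_n(\Hq)$ and $\Spin(9,1)$, respectively. Indeed, for $S$ in one of these groups, $S^T$ preserves volume and maps each line conformally onto a line. Hence
\[
|P_L(SK)|=|S^T\theta|^k\,|P_{S^TL}K|\qquad\text{for every unit vector }\theta\in L .
\]
The invariance follows from \eqref{eq:cover}, because the map $\theta\mapsto S^T\theta/|S^T\theta|$ of the sphere has Jacobian $|S^T\theta|^{-kn}$.
\end{remark}

\begin{remark}
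For these families the exponent $s=d$ is the largest possible. If $K$ is a non-spherical ellipsoid giving equality in \eqref{eq:lines}, then $r(P_LK)$ is not constant. By the strict Jensen inequality, \eqref{eq:main} fails for $K$ with every $s>d$. Particular uniform covers may admit larger exponents, as the full Grassmannian does for convex bodies \cite{MY}, and we do not determine the best exponent for each family. We also leave open whether $s=d$ is admissible for all uniform covers of odd codimension.
\end{remark}

\end{document}
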